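\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=15cm,textheight=22.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathsf d}

\title{\bf On revivals and ringing effects at algebraic times\\ for periodic solutions to the Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small
We study the Schr\"odinger equation on the torus $\T^d$ with piecewise constant initial data. On the circle the jumps reappear at rational times and at no others. We show that this dichotomy fails when $d\ge2$, and find the law that replaces it. Each flat interface determines a totally real number field of revival times, and every totally real field arises in this way. For polyhedral data in any dimension, and for piecewise analytic apertures in the plane, the solution is uniformly bounded, and it is continuous precisely at the irrational times outside these fields. For polyhedral data we also determine the ringing effect near every point of space-time.}

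\medskip
\centerline{\small\bf Keywords: Talbot effect; ringing effect; Schr\"odinger equation;}
\centerline{\small\bf totally real fields; Weyl sums}

\section{Introduction}

Our subject is the equation
\begin{equation}\label{eq}
\Delta U(t,x)=2\pi i\,U_t(t,x),\qquad x\in\T^d=\R^d/\Z^d,
\end{equation}
with piecewise constant initial data $f$. With $e(\xi)=e^{2\pi i\xi}$, the weak solution is
\begin{equation}\label{series}
U(t,x)\sim\sum_{k\in\Z^d}\hat f(k)\,e(t|k|^2+k\cdot x).
\end{equation}
For $d=2$ this is the paraxial light field at distance $t$ behind a periodic screen with transmission function $f$. The first question to ask is at which distances the sharp edges of the screen come back into view.

For $d=1$ the answer is classical. At a rational time $U$ is a finite combination of translates of $f$, which explains the images seen by Talbot 1836 (see Berry \& Klein 1996 and Olver 2010). At every other time $U$ is continuous. This is a theorem of Oskolkov 1992, which rests on Arkhipov \& Oskolkov 1989 and also shows that $U$ is bounded. The dichotomy underlies the later work on the subject, such as the study of irrational times by Kapitanski \& Rodnianski 1999 and Rodnianski 2000, and the extension to the cubic equation by Erdo\u gan \& Tzirakis 2013. McLaughlin \& Pitt 2011 examined the passage from one regime to the other. For equations of any order, and along sequences of times obeying a Diophantine condition, they showed that the jumps at a rational time are approached with the ringing effect familiar from the whole line (see DiFranco \& McLaughlin 2005 and Biondini \& Trogdon 2017).

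Much less is known when $d\ge2$. The formula at rational times is unchanged, and the one-dimensional theory applies to products of functions of the separate coordinates. Erdo\u gan, Huynh \& McConnell 2023 treated polygons and polytopes at almost every time, where the solution is continuous with a fractal graph. Taylor 2006 analysed piecewise smooth data in $\R^2$ at small times. We know of no earlier result which covers all times for a tilted square or a disc on $\T^2$.

A tilted square already shows that the classical dichotomy is false. Let $\nu_1=(\cos\frac\pi8,\sin\frac\pi8)$ and $\nu_2=(-\sin\frac\pi8,\cos\frac\pi8)$, and let $f$ be the periodised characteristic function of the square $|\nu_1\cdot x|,|\nu_2\cdot x|<1/4$. We have the identity
\begin{equation}\label{ident}
\sqrt2\,|k|^2=(k_1^2+2k_1k_2-k_2^2)+2\sqrt2\,(\nu_2\cdot k)^2,
\end{equation}
and the first term on the right is an integer. At time $\sqrt2$ the net dispersion is therefore in the direction $\nu_2$ alone. It acts along two of the sides of the square, and cannot smooth the jumps across them. We shall see in section 3 that $U(\sqrt2,\cdot)$ is continuous on no open set.

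To describe all such times we need some definitions.

\begin{definition}
Let $\mathscr D$ be the class of non-constant functions which are finite linear combinations of functions $\sum_{l\in\Z^d}\chi_\Omega(x+l)$. Here $\Omega$ is a bounded convex polytope or, if $d=2$, any Jordan domain bounded by finitely many compact real-analytic arcs. We call $f\in\mathscr D$ polyhedral if only polytopes are needed. Let $\mathscr N=\mathscr N(f)$ be the finite set of unit vectors $\nu$, taken up to sign, such that $f$ jumps across an open piece of some hyperplane with normal $\nu$. For any unit vector $\nu$ put
$$K_\nu=\{t\in\R:\ A\nu=t\nu\text{ for some rational symmetric matrix }A\},$$
and define the set of revival times of $f$ to be $\mathscr R=\Q\cup\bigcup_{\nu\in\mathscr N}K_\nu$.
\end{definition}

\begin{lemma}\label{field}
{\rm 1.} $K_\nu$ is a totally real number field of degree at most $d$. If $\nu$ is parallel to an integer vector then $K_\nu=\Q$.

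\noindent{\rm 2.} Every totally real number field in $\R$ is $K_\nu$ for some $d$ and $\nu$.

\noindent{\rm 3.} Let $d=2$ and $\nu=(\cos\theta,\sin\theta)$. If $(\cos2\theta,\sin2\theta)$ is parallel to an integer vector $(a,b)$ then $K_\nu=\Q(\sqrt{a^2+b^2})$, and otherwise $K_\nu=\Q$. In particular perpendicular vectors have the same field.
\end{lemma}

Our main result is the following. Throughout, a function is called continuous if it agrees almost everywhere with a continuous function.

\begin{theorem}\label{main}
Let $f\in\mathscr D$, and let $U$ be the solution \eqref{series}.

\noindent{\rm 1.} $\sup_{t\in\R}\|U(t,\cdot)\|_\infty<\infty$.

\noindent{\rm 2.} If $t_0\notin\mathscr R$ then $U(t_0,\cdot)$ is continuous, and $\|U(t,\cdot)-U(t_0,\cdot)\|_\infty\to0$ as $t\to t_0$.

\noindent{\rm 3.} If $t_0\in\mathscr R$ then $U(t_0,\cdot)$ is not continuous.
\end{theorem}

Thus a grating of discs, or of polygons in general position, obeys the classical dichotomy, while the square above is discontinuous exactly at the times in $\Q(\sqrt2)$. Algebraic irrationals are among the times furthest from resonance in one dimension, by Roth's theorem. Yet every totally real algebraic number is a revival time for some polytope.

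The next theorem describes the revived jumps and the ringing which accompanies them. There is no condition on the way in which $t$ approaches $t_0$.

\begin{theorem}\label{ring}
Let $f$ be polyhedral, and let $t_0\in\R$ and $x_0\in\R^d$. The following limits hold in $L^\infty_{\rm loc}(\R^d)$ as $\ep\to0^+$.

\noindent{\rm 1.} $U(t_0,x_0+\ep y)$ tends to a function $g(y)$. This is constant on each of the cones cut out by the hyperplanes $\nu^\perp$ with $\nu\in\mathscr N$ and $t_0\in K_\nu$.

\noindent{\rm 2.} $U(t_0\pm\ep^2,x_0+\ep y)$ tends to the value at time $\pm1$ of the solution to \eqref{eq} on $\R^d$ with initial data $g$. In particular, if
\begin{equation}\label{step}
g(y)=c+\tfrac12J\sgn(\nu\cdot y),
\end{equation}
then
$$U(t_0\pm\ep^2,x_0+\ep y)\longrightarrow c+\tfrac12J\,{\rm Erf}\Big(\sqrt{\tfrac\pi2}\,e^{\pm i\pi/4}\,\nu\cdot y\Big).$$

\noindent{\rm 3.} If $\nu\in\mathscr N$ and $t_0\in K_\nu$, then \eqref{step} holds with $J\ne0$ for all $x_0$ in a subset of positive measure of some hyperplane with normal $\nu$.
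\end{theorem}

The revival times are stable under perturbation of the equation.

\begin{corollary}\label{pot}
Let $V(t,x)$ be a complex potential with $\sum_l|\hat V(t,l)|$ locally integrable in $t$, and let $U_V$ solve $\Delta U+VU=2\pi iU_t$ with initial data $f\in\mathscr D$. Then $U_V$ is bounded on bounded time intervals, and $U_V(t,\cdot)$ is continuous if and only if $t\notin\mathscr R$.
\end{corollary}

This includes the nonlinear Hartree equation, in which $V=w*|U|^2$ with $w$ real and $\sum|\hat w(l)|<\infty$. The restrictions on curved interfaces in the theorems reflect focusing. In $\R^d$ the wave from a ball oscillates at the centre with amplitude of order $t^{1-d/2}$ as $t\to0$. So boundedness is not to be expected for curved interfaces when $d\ge3$, nor Theorem~\ref{ring} when $d=2$. We do not treat equations of higher order.

The proof follows Arkhipov and Oskolkov in separating major from minor arcs. Near a corner, however, \eqref{series} is a $d$-parameter singular sum over skew boxes, and such sums can be unbounded for other quadratic phases (compare Fefferman 1971 and Garaev 2002). The major arcs turn out to be indexed by rational symmetric matrices $A$ in place of fractions. A Cauchy--Schwarz inequality for the indefinite matrix $tI-A$ then shows that only $O(\log^d(1/\delta))$ of the dyadic boxes can contribute more than $\delta$.

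Section 2 contains the proof of Lemma~\ref{field}, and section 3 that of item 3 of Theorem~\ref{main}. After three elementary lemmas in section 4, flat interfaces are treated in sections 5 and 6, and curved ones in section 7. Theorem~\ref{ring} is proved in section 8 and Corollary~\ref{pot} in section 9.

We write $\|\theta\|$ for the distance from $\theta$ to the nearest integer. Implied constants, and the positive constant $C$, may depend on $f$ and on fixed cutoff functions but never on $t$ or $x$, and $C$ may change at each occurrence. Always $0<\delta\le1/2$, so that constants can be absorbed into $\delta^{-C}$.

\section{Proof of Lemma \ref{field}}

The set $K_\nu$ is a rational vector space containing $1$. It is closed under squaring, since $A^2$ is symmetric, and so it is a ring. Its elements are algebraic with only real conjugates, so it is a totally real field. The rational span $E$ of the coordinates of $\nu$ is a non-zero vector space over $K_\nu$. Hence $[K_\nu:\Q]\le\dim_\Q E\le d$, which proves item 1.

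Item 2 is essentially known (see Krakowski 1958). Let $K$ be totally real of degree $n$. The form ${\rm Tr}(\alpha\beta)$ is positive definite, so by diagonalisation and the four squares theorem there is a linear isometry $\iota:K\to\Q^{4n}$. Multiplication by $t\in K$ is self-adjoint. Extending it by zero on $\iota(K)^\perp$ gives a rational symmetric matrix $A_t$. If $\omega_i$ and $\omega_i^*$ are dual bases of $K$, then $v=\sum\omega_i^*\iota(\omega_i)$ satisfies $A_tv=tv$ for all $t\in K$. So $K\subseteq K_\nu$ for $\nu=v/|v|$. The coordinates of $v$ lie in $K$, so $\dim_\Q E\le n$ and $K_\nu=K$.

For item 3, a non-scalar $A$ differs by a rational scalar from some $\left(\begin{smallmatrix}a&b\\ b&-a\end{smallmatrix}\right)$. This has eigenvalues $\pm\sqrt{a^2+b^2}$, and $\nu$ is an eigenvector exactly when $(\cos2\theta,\sin2\theta)$ is parallel to $(a,b)$.

\section{Discontinuities at revival times}

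For a real symmetric matrix $B$ let $T_B$ be the Fourier multiplier $e(k\cdot Bk)$, on $\T^d$ or on $\R^d$. If $A$ is symmetric and $qA$ is integral, then $e(k\cdot Ak)$ has period $q$ in each coordinate of $k\in\Z^d$. Thus
\begin{equation}\label{gauss}
e(k\cdot Ak)=\sum_{b\,({\rm mod}\,q)}G_b\,e(k\cdot b/q),\qquad |G_b|\le1,
\end{equation}
and $T_A$ is a finite combination of translations. Put $B=tI-A$, so that $f=T_{-A}T_{-B}U(t,\cdot)$. Comparing Fourier series we find, for every Schwartz function $\Theta$,
\begin{equation}\label{dual}
\int_{\R^d}f(x)\Theta(x)\,dx=\sum_{b\,({\rm mod}\,q)}G'_b\int_{\R^d}U(t,x+b/q)\,T_{-B}\Theta(x)\,dx,
\end{equation}
where $G_b'$ are the coefficients in \eqref{gauss} for $-A$.

If $t$ is rational we take $A=tI$. Then $f$ is a finite combination of translates of $U(t,\cdot)$, which therefore cannot be continuous.

Now let $A\nu=t\nu$ with $\nu\in\mathscr N$. Choose a point $p$ near which $f$ takes one value on each side of $p+\nu^\perp$, with jump $J\ne0$. Writing $x=p+s\nu+z$ with $z\in\nu^\perp$, put
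\begin{equation}\label{plate}
\Theta_\ep(x)=\ep^{-1}\theta(s/\ep)\,w(z).
\end{equation}
Here $\theta$ and $w$ are smooth and compactly supported, $\theta$ is odd, and $\int_0^\infty\theta=\int w=1$. If the support of $w$ is close to $0$ and $\ep$ is small, the left side of \eqref{dual} equals $J$. Since $B\nu=0$, the operator $T_{-B}$ merely replaces $w$ by another Schwartz function of $z$, independent of $\ep$. If $U(t,\cdot)$ were continuous, the right side of \eqref{dual} would tend to $0$ with $\ep$, because $\theta$ is odd. This proves item 3 of Theorem~\ref{main}.

For the square in the introduction, \eqref{ident} gives $U(\sqrt2,\cdot)=T_Bf$ with $k\cdot Bk=2\sqrt2(\nu_2\cdot k)^2$. Take $\nu=\nu_1$ and $p=\nu_1/4$. Since $\cos\frac\pi8\notin\Q(\sqrt2)$, the number $\nu_1\cdot l$ is irrational for all non-zero $l\in\Z^2$. So the line $p+\R\nu_2$ contains just one side of one of the squares. For any $w\in C_c^\infty(\R)$, dominated convergence now gives
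$$\int U(\sqrt2,x)\Theta_\ep(x)\,dx=\int f\,T_B\Theta_\ep\,dx\longrightarrow-\int\Phi(z)w(z)\,dz,$$
where $\Phi$ is the solution on the whole line, at time $2\sqrt2$, with data $\chi_{[-1/4,1/4]}$. As $\Phi$ is analytic and non-zero, $U(\sqrt2,\cdot)$ is not continuous near any point of the line. The line is dense in $\T^2$, so the claim made in the introduction follows.

\section{Three auxiliary lemmas}

The first lemma is a standard one due to Vinogradov (compare Green \& Tao 2012, Lemma 3.2).

\begin{lemma}\label{vin}
Suppose that $\|\theta h\|\le\ep$ for at least $\rho N$ integers $h\in[0,N]$, where $\rho N\ge2$ and $8\ep\le\rho\le1$. Then $\|q\theta\|\le32\ep/(\rho^2N)$ for some positive integer $q\le2/\rho$.
\end{lemma}

\begin{proof}
Two of the integers differ by some $q\le2/\rho$, and then $\eta=\|q\theta\|\le2\ep$. Suppose $\eta>0$. In each class modulo $q$ the numbers $\theta h$ advance modulo $1$ in steps of $\eta$. They pass within $\ep$ of an integer at most $\eta N/q+2$ times, each time for at most $4\ep/\eta$ terms. So $\rho N\le4\ep N+8q\ep/\eta$, which gives the result.
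\end{proof}

\begin{lemma}\label{cluster}
Let $\lambda$ be a real linear form on $\R^n$, let $H\ge2$, and let $j\in\{1,2\}$. There are $O_n(\log H)$ powers of two $L$ for which $H^{-1}\le L^j|\lambda(z)|\le H$ for some $z\in\Z^n$ with $|z|\le H$.
\end{lemma}

\begin{proof}
Among the integer points with $|z|\le H$, choose $z_1,\dots,z_n$ in turn so that $z_i$ minimises $|\lambda|$ outside the span of its predecessors. Given another such point $z\ne0$, let $i$ be least with $z$ in the span of $z_1,\dots,z_i$. By this choice and Cramer's rule,
$$|\lambda(z_i)|\le|\lambda(z)|\le H^{O_n(1)}|\lambda(z_i)|.$$
So $L$ lies in one of $n$ intervals whose endpoints have ratio $H^{O_n(1)}$.
\end{proof}

The third lemma is the substitute for positive definiteness mentioned in the introduction.

\begin{lemma}\label{cs}
Let $A$ be a symmetric matrix with $qA$ integral, and suppose that $q$ and the norm of $A$ are at most $H$, where $H\ge2$. For any real $t$ put $B=tI-A$ and $\varrho(v)=|Bv|+|v\cdot Bv|^{1/2}$. Then
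$$|v\cdot Bw|\le H^C\varrho(v)\varrho(w)\qquad(v,w\in\R^d).$$
\end{lemma}

\begin{proof}
The minimal polynomial of $qA$ has a non-zero integer discriminant, so distinct eigenvalues of $A$ differ by at least $H^{-C}$. Let $\beta$ be an eigenvalue of $B$ of least modulus, and let $P$ be the orthogonal projection onto its eigenspace. The other eigenvalues of $B$ have modulus at least $H^{-C}$, so $|v-Pv|\le H^C|Bv|$. Hence
$$|v\cdot Bw-\beta\,Pv\cdot Pw|=|(v-Pv)\cdot Bw|\le H^C|Bv|\,|Bw|.$$
The case $w=v$ gives $|\beta|\,|Pv|^2\le H^C\varrho(v)^2$. Inserting this, and the same bound for $w$, proves the lemma.
\end{proof}

\section{Corner series and a Weyl inequality for skew boxes}

Fix a basis $\nu_1,\dots,\nu_d$ of $\R^d$ consisting of unit vectors, and write $k=\sum\xi_i\nu_i$. Let $\xi^{(i)}$ denote $\xi$ with the sign of $\xi_i$ reversed. A \emph{corner series} for this basis is a series
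$$u(t,x)\sim\sum_{k\in\Z^d}m(\xi)\,e(t|k|^2+k\cdot x),$$
where $m$ is smooth and satisfies, for all multi-indices $\alpha$ and all $i$,
\begin{equation}\label{symbol}
\partial^\alpha m(\xi)\ll_\alpha\prod_j(1+|\xi_j|)^{-1-\alpha_j},\qquad
m(\xi)+m(\xi^{(i)})\ll\frac1{1+|\xi_i|}\prod_j\frac1{1+|\xi_j|}.
\end{equation}
The basic example is the solution whose data is the periodisation of
\begin{equation}\label{corner}
F(x)=\phi(x)\prod_{i\le r}\sgn y_i,\qquad y_i=\nu_i\cdot x,\quad\phi\in C_c^\infty(\R^d),\quad0\le r\le d.
\end{equation}
Indeed $k\cdot x=\sum\xi_iy_i$, and the first bound in \eqref{symbol} follows on integrating by parts $\alpha_j+1$ times in each $y_j$. The part of $F$ which is even in $y_i$ has no jump at $y_i=0$. This allows one more integration by parts in $y_i$, and gives the second bound.

\emph{Polyhedral data.} Near any point $p$, a polyhedral $f$ is almost everywhere a function of the signs $s_\nu=\sgn\nu\cdot(x-p)$ with $\nu\in\mathscr N$, since it does not change across any other hyperplane. It is thus a linear combination of products of distinct $s_\nu$. If $\sum_{\nu\in S}c_\nu\nu=0$ with all $c_\nu\ne0$, then
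$$\prod_{\nu\in S}(1+s_\nu\sgn c_\nu)=0$$
almost everywhere. This relation (see Varchenko \& Gelfand 1987) expresses $\prod_{\nu\in S}s_\nu$ by shorter products. By induction we need only products over linearly independent sets, and we complete these to bases with coordinate vectors. A partition of unity now writes $f$ as a finite sum of translates of periodisations of functions \eqref{corner}, with $\nu_1,\dots,\nu_r\in\mathscr N$.

\emph{Planar data.} If $d=2$ and $f\in\mathscr D$, then $\nabla f$ is a finite linear combination of measures $\nu\,ds$ on analytic arcs $\gamma$, where $\nu$ is the unit normal. After cancellation, the straight arcs have their normals in $\mathscr N$. So $U-\hat f(0)$ is a finite linear combination of series
\begin{equation}\label{arc}
u_\gamma(t,x)\sim\sum_{k\ne0}e(t|k|^2+k\cdot x)\int_\gamma\frac{k\cdot\nu}{2\pi i|k|^2}\,e(-k\cdot y)\,ds(y).
\end{equation}
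For a segment of length $\ell$, take the basis consisting of its normal and tangent. Up to a translation the coefficient in \eqref{arc} is $\xi_1\hat\chi_{[0,\ell]}(\xi_2)/(2\pi i|\xi|^2)$. We may multiply this by a smooth radial function which vanishes near $0$ and equals $1$ for $|\xi|\ge1$. Also $\chi_{[0,\ell]}(s)=\phi(s)(\sgn s-\sgn(s-\ell))$ for a suitable $\phi\in C_c^\infty$. It follows that $u_\gamma$ is a sum of translates of two corner series.

In both cases Lemma~\ref{field} shows that $K_{\nu_i}\subseteq\mathscr R$ for every basis vector used. So it remains to study one corner series, and one series \eqref{arc} for a curved arc.

Fix an even smooth $\varphi$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\varphi_1=\varphi$, and $\varphi_n(\xi)=\varphi(\xi/n)-\varphi(2\xi/n)$ for $n=2,4,8,\dots$. For $L=(L_1,\dots,L_d)$ with each $L_i\in\{1,2,4,\dots\}$, define
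\begin{align*}
S_L(t,x)&=\sum_km(\xi)\prod_i\varphi_{L_i}(\xi_i)\,e(t|k|^2+k\cdot x)\\
&=\frac1{L_1\cdots L_d}\sum_kw_L\Big(\frac{\xi_1}{L_1},\dots,\frac{\xi_d}{L_d}\Big)e(t|k|^2+k\cdot x).
\end{align*}
By \eqref{symbol} the functions $w_L$ are supported in $[-2,2]^d$ and have uniformly bounded derivatives of each order, and the part of $w_L$ which is even in the $i$th variable is $O(1/L_i)$. In particular $S_L\ll1$. Also $u=\sum_LS_L$ in $L^2$.

\begin{proposition}\label{weyl}
If $|S_L(t,x)|\ge\delta$, there is a positive integer $q\le\delta^{-C}$ and a symmetric matrix $A$, with $qA$ integral, such that $B=tI-A$ satisfies
\begin{equation}\label{major}
L_iL_j|B_{ij}|\le\delta^{-C}\qquad(1\le i,j\le d),\qquad\text{where }B_{ij}=\nu_i\cdot B\nu_j.
\end{equation}
\end{proposition}

\begin{proof}
We may assume $0\le t\le1$. Put $|k|_L=\max|\xi_i|/L_i$. By reduction theory (see Cassels 1959), $\Z^d$ has a basis $v_1,\dots,v_d$ such that
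$$\Big|\sum z_jv_j\Big|_L\asymp\max_j|z_j|/N_j\qquad(z\in\R^d),\qquad N_j=1/|v_j|_L,$$
with constants depending only on $d$. Comparing volumes gives $\prod N_j\asymp\prod L_i$. The dual basis satisfies
\begin{equation}\label{dualbasis}
|k\cdot v_j^*|\ll N_j|k|_L\ll N_j|k|,
\end{equation}
and so $1\le|v_j^*|\ll N_j$. In the coordinates $z_j$ the weight is a function of the $z_j/N_j$ with bounded support and bounded derivatives. The quadratic part of the phase is $\sum\alpha_{ij}z_iz_j$, where $\alpha_{ij}=t\,v_i\cdot v_j$.

Call $j$ \emph{long} if $N_j\ge\delta^{-C_0}$, where $C_0$ is a large constant, and \emph{short} otherwise. We can fix the short variables so that the sum over the long ones is $\gg\delta N^*$, where $N^*=\prod_{j\text{ long}}N_j$. For a long index $i$, squaring and summing by parts in $z_i$ gives
$$\delta^2N^*\ll\sum_h\min\Big(1,\frac1{N_i\|2\sum_j\alpha_{ij}h_j\|}\Big),$$
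where $j$ runs over the long indices and $|h_j|\ll N_j$. So $\|2\sum_j\alpha_{ij}h_j\|\ll\delta^{-2}/N_i$ for $\gg\delta^2N^*$ vectors $h$. Fix all coordinates but one, and take differences. We find that $\|2\alpha_{ij}h\|\ll\delta^{-2}/N_i$ for $\gg\delta^2N_j$ integers $0\le h\ll N_j$. If $C_0$ is large enough then Lemma~\ref{vin} applies. It gives rationals $a_{ij}=a_{ji}$, with a common denominator $q_0\le\delta^{-C}$, such that
\begin{equation}\label{long}
|\alpha_{ij}-a_{ij}|\le\delta^{-C}/(N_iN_j)\qquad(i,j\text{ long}).
\end{equation}

This says nothing about the terms which mix long and short variables, so we remove those by an orthogonal splitting. Let $\Pi$ be the orthogonal projection onto the span of the long $v_j$, which may be zero. The orthogonal complement is spanned by the short $v_j^*$. Their Gram matrix $\Gamma$ is integral, with entries and determinant $D$ at most $\delta^{-C}$, and
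$$k-\Pi k=\sum_{i,j\text{ short}}(\Gamma^{-1})_{ij}(k\cdot v_j^*)\,v_i^*.$$
Hence $D\Pi$ is integral, and $|k-\Pi k|\le\delta^{-C}|k|_L$ by \eqref{dualbasis}. Therefore $\Pi k=\sum_{j\text{ long}}\zeta_j(k)v_j$, where the linear forms $D\zeta_j$ are integral and $|\zeta_j(k)|\le\delta^{-C}N_j|k|_L$. Define $A$ by $k\cdot Ak'=\sum a_{ij}\zeta_i(k)\zeta_j(k')$, and put $q=q_0D^2$. By \eqref{long},
$$k\cdot Bk'=\sum_{i,j\text{ long}}(\alpha_{ij}-a_{ij})\zeta_i(k)\zeta_j(k')+t\,(k-\Pi k)\cdot(k'-\Pi k')$$
has modulus at most $\delta^{-C}|k|_L|k'|_L$. Since $|\nu_i|_L=1/L_i$, this is \eqref{major}.
\end{proof}

\section{Bounding the contribution from flat interfaces}

Since all $L_j\ge1$, the bound \eqref{major} implies, in the notation of Lemma~\ref{cs},
\begin{equation}\label{rho}
L_i\varrho(\nu_i)\le\delta^{-C}\qquad(1\le i\le d).
\end{equation}
It also shows that the norm of $A$ is at most $|t|+\delta^{-C}$.

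\begin{proposition}\label{level}
For all $t$ and $x$ there are $O(\log^d(1/\delta))$ values of $L$ with $|S_L(t,x)|\ge\delta$.
\end{proposition}

\begin{proof}
We may assume $t\in[0,1]$ and $x\in[0,1]^d$. Take such an $L$, and let $q,A,B$ be as in Proposition~\ref{weyl}. By \eqref{gauss} and Poisson summation,
$$S_L(t,x)=\sum_{b\in\Z^d}G_b\,\mathcal I(x+b/q),$$
where $G_b$ is extended periodically and, with $c=|\det(\nu_1,\dots,\nu_d)|$,
$$\mathcal I(z)=c\int w_L(\eta)\,e\Big(\sum_{i,j}L_iL_jB_{ij}\eta_i\eta_j+\sum_iL_i(\nu_i\cdot z)\eta_i\Big)d\eta.$$
Integration by parts and \eqref{major} give
$$\mathcal I(z)\ll\delta^{-C}\Big(1+\sum_iL_i|\nu_i\cdot z|\Big)^{-d-1}\ll\delta^{-C}(1+|z|)^{-d-1}.$$
The terms with $|b|>\delta^{-C}$ therefore contribute less than $\delta/2$. So there is a point $z=x+b/q$ with $|b|\le\delta^{-C}$ and $|\mathcal I(z)|\ge\delta^C$. By the same estimate,
\begin{equation}\label{upper}
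L_i|\nu_i\cdot z|\le\delta^{-C}\qquad(1\le i\le d).
\end{equation}

Now fix $i$. If we delete the terms containing $\eta_i$ from the phase, the integral becomes $O(1/L_i)$, because $w_L$ is odd in $\eta_i$ up to that error. The change in the integral is
$$\ll L_i|\nu_i\cdot z|+\sum_jL_iL_j|B_{ij}|\ll L_i|\nu_i\cdot z|+\delta^{-C}L_i\varrho(\nu_i),$$
by Lemma~\ref{cs} and \eqref{rho}. Consequently
$$1/L_i+L_i|\nu_i\cdot z|+L_i\varrho(\nu_i)\ge\delta^C.$$
Combine this with \eqref{rho} and \eqref{upper}. Either $L_i\le\delta^{-C}$, or one of the numbers
$$L_i|q\,\nu_i\cdot z|,\qquad L_i^2|qB_{ii}|,\qquad L_i|(qB\nu_i)_l|\quad(1\le l\le d)$$
lies in $[\delta^C,\delta^{-C}]$. The expressions inside the absolute values are linear forms in the integer vector $(q,b,qA)$, whose length is at most $\delta^{-C}$. The coefficients of these forms depend only on $t$, $x$ and the basis. By Lemma~\ref{cluster}, each $L_i$ lies in a set of $O(\log(1/\delta))$ values determined by $t$, $x$ and $\delta$.
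\end{proof}

Grouping the terms by size, we obtain, uniformly in $t$ and $x$,
\begin{equation}\label{abs}
\sum_L|S_L(t,x)|\ll1,\qquad\sum_{L:\ |S_L(t,x)|<\delta}|S_L(t,x)|\ll\delta^{1/2}.
\end{equation}
The first estimate shows that $u$ is bounded. To use the second we must locate the large terms. Given $t_0$, call $P\subseteq\{1,\dots,d\}$ \emph{admissible} if a single rational symmetric matrix $A$ satisfies $A\nu_i=t_0\nu_i$ for all $i\in P$.

\begin{lemma}\label{locate}
Given $t_0$ and $\delta$, there are $\kappa>0$ and a power of two $M$ with the following property. If $|t-t_0|\le\kappa$ and $|S_L(t,x)|\ge\delta$, then $P=\{i:L_i>M\}$ is admissible, and $L_i^2|t-t_0|\le\delta^{-C}$ for all $i\in P$.
\end{lemma}

\begin{proof}
For $|t-t_0|\le1$, the matrices $A$ given by Proposition~\ref{weyl} lie in a finite set depending only on $t_0$ and $\delta$. Choose $\kappa\le1$ so that every non-zero $|t_0\nu_i-A\nu_i|$ with $A$ in this set is at least $2\kappa$. If $A\nu_i\ne t_0\nu_i$ then $|B\nu_i|\ge\kappa$, so \eqref{rho} gives $L_i\le\delta^{-C}/\kappa$. We take $M$ larger than this. For $i\in P$ we then have $A\nu_i=t_0\nu_i$ and $B_{ii}=t-t_0$, and \eqref{major} completes the proof.
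\end{proof}

If $t_0\notin\mathscr R$ then only the empty set is admissible. By \eqref{abs},
$$u(t,x)=\sum_{L_1,\dots,L_d\le M}S_L(t,x)+O(\delta^{1/2})\qquad(|t-t_0|\le\kappa).$$
The finite sum is continuous in $(t,x)$, and $\delta$ is arbitrary. So items 1 and 2 of Theorem~\ref{main} hold for every corner series in section 5. This proves the theorem for polyhedral data.

\section{Bounding the contribution from curved edges}

Let $d=2$, and let $\gamma$ be an analytic arc which is not straight. We show that $u_\gamma$ is bounded, and that it satisfies item 2 of Theorem~\ref{main} at every irrational $t_0$. This will complete the proof of that theorem.

Parametrise $\gamma$ by arclength as $y(s)$, $0\le s\le\ell$, with tangent $\tau(s)$. After subdividing, we may assume that the curvature does not change sign and that $\ell\max|y''|\le1/4$. Then a line meets $\gamma$ at most twice, and the part of $\gamma$ in a disc of radius $R$ has length $O(R)$. By analyticity and compactness there is an integer $\mu\ge2$ such that, for each $s$ and each unit vector $\omega$, one of the first $\mu$ derivatives of $\omega\cdot y(s)$ is non-zero. Van der Corput's lemma and the accompanying sublevel estimate (see Stein 1993, Chapter VIII) give
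\begin{equation}\label{vdc}
\int_\gamma e(-k\cdot y)\,ds\ll|k|^{-1/\mu},\qquad{\rm meas}\{s:|\omega\cdot\tau(s)|\le\rho\}\ll\rho^{1/\mu}.
\end{equation}
Put $\sigma=1/(2\mu-1)$, and let $\dd(z)$ be the distance from $z$ to $\gamma$.

With $\psi(k)=\varphi(|k|)-\varphi(2|k|)$ we have $u_\gamma=\sum U_N$ as distributions, where $N=1,2,4,\dots$ and
$$U_N(t,x)=\int_\gamma\mathbf P(x-y)\cdot\nu\,ds,\qquad\mathbf P(w)=\sum_k\psi(k/N)\frac{k}{2\pi i|k|^2}\,e(t|k|^2+k\cdot w).$$

\medskip\noindent\emph{Estimates near a rational time.} Let $a/q$ be in lowest terms, and put
$$\beta=t-a/q,\qquad r=1/N+N|\beta|.$$
For $A=(a/q)I$ the coefficients in \eqref{gauss} are products of two normalised Gauss sums, so $|G_b|\le2/q$. Poisson summation gives
$$\mathbf P(w)=\sum_{b\in\Z^2}G_b\,\mathbf K(w+b/q),\qquad\mathbf K(w)=\int\psi(k/N)\frac{k}{2\pi i|k|^2}\,e(\beta|k|^2+k\cdot w)\,dk.$$
By symmetry $\mathbf K(w)$ is a scalar multiple of $w$. Moreover
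\begin{equation}\label{kernel}
\mathbf K(w)=r^{-1}E(w)\,\mathbf a(w/r),
\end{equation}
where $\mathbf a$ lies in a bounded set of Schwartz functions. If $N^2|\beta|\le1$ this holds with $E=1$, by rescaling. Otherwise it holds with $E(w)=e(-|w|^2/4\beta)$, on completing the square and using the Fourier transform of a Gaussian.

Put $v_N(z)=\int_\gamma\mathbf K(z-y)\cdot\nu\,ds$. If $(\rho,\vartheta)$ are the polar coordinates of $y-z$, then
$$|v_N(z)|\le\int_\gamma\rho\,|\mathbf K(z-y)|\,|d\vartheta|\ll\int_\gamma\frac\rho r\Big(1+\frac\rho r\Big)^{-7}|d\vartheta|.$$
The total variation of $\vartheta$ is at most $4\pi$, and each dyadic range of $r$ arises from $O(1)$ values of $N$. So for any $D>0$,
\begin{equation}\label{v1}
\sum_{N:\ r\le D}|v_N(z)|\ll(1+\dd(z)/D)^{-6}.
\end{equation}
We also have, for $r\le2$,
\begin{equation}\label{v2}
v_N(z)\ll\big((Nr)^{-1/2}+r\big)(1+\dd(z)/r)^{-5}.
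\end{equation}
This follows from \eqref{v1} if $N^2|\beta|\le1$ or $\dd(z)>\ell$. In the remaining case $|z-y(s)|^2$ has second derivative at least $1$. The amplitude $\mathbf a((z-y)/r)\cdot\nu$ has supremum and variation $O((1+\dd(z)/r)^{-5})$. So van der Corput's lemma applied to \eqref{kernel} gives \eqref{v2}, since $r^{-1}|\beta|^{1/2}\ll(Nr)^{-1/2}$.

Next we count the $b$ with $\dd(x+b/q)\le D$, by a classical argument. Take a Schwartz function $\Psi\ge0$, at least $1$ on the disc of radius $2$, with $\hat\Psi$ compactly supported. For $D\le2$, Poisson summation and \eqref{vdc} bound the count by
$$\ll\frac1D\sum_b\int_\gamma\Psi\Big(\frac{x+b/q-y}D\Big)ds\ll q^2D\Big(1+\sum_{0<|k|\ll1/(qD)}|qk|^{-1/\mu}\Big)\ll q^2D+D^{1/\mu-1}.$$
The count increases with $D$, and the two terms balance at $D=q^{-1-\sigma}$. So it is $O(q^2D+q^{1-\sigma})$ for $D\le2$, and it is trivially $O(q^2D^2)$ for $D>2$. Summing \eqref{v1} and \eqref{v2} over $z=x+b/q$, we obtain
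\begin{gather}
\sum_{N:\ r\le q^{-1-\sigma}}|U_N|\ll q^{-\sigma},\label{deep}\\
U_N\ll\big((Nr)^{-1/2}+r\big)(q^{-\sigma}+qr)\qquad(r\le2).\label{single}
\end{gather}
By Dirichlet's theorem we can always choose $q\le N$ with $\|qt\|\le1/N$, and then $1/N\le r\le2/q$. For this choice \eqref{single} and \eqref{kernel} give
\begin{equation}\label{triv}
U_N\ll1,\qquad\mathbf P\ll N/q.
\end{equation}

\begin{proposition}\label{curve}
If $|U_N(t,x)|\ge\delta$, then $\|qt\|\le\delta^{-C}/N$ for some positive integer $q\le\delta^{-C}$.
\end{proposition}

\begin{proof}
Let $Z\ge8$ be a large fixed power of $1/\delta$, and put $M=Z^{6\mu+2}$. We may assume $N>M^3$, since otherwise $q=1$ will do.

Suppose first that $\|qt\|\le Z/N$ for some $q\le N/Z^2$, and take the least such $q$. If $q\le Z^3$ we are done. Otherwise $r\le2Z^{-2}$, $qr\le2Z$, and $(Nr)^{-1/2}qr=(q/N)^{1/2}(qr)^{1/2}\ll Z^{-1/2}$. Then \eqref{single} gives $U_N\ll Z^{-1/2}+Z^{-3\sigma}$, contrary to $|U_N|\ge\delta$.

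Now suppose that there is no such $q$. We shall show that $U_N\ll Z^{-1/2}$, which is again a contradiction. By \eqref{triv} we have $\mathbf P\ll Z^2$, and so $\nabla\mathbf P\ll NZ^2$ by Bernstein's inequality. Put $W=N/M$, and fix $\phi\in C_c^\infty(\R)$ of integral $1$. We shift $s$ by $\lambda/W$, average against $\phi(\lambda)$, and replace the arc by its tangent. The error is $O(Z^2/W+NZ^2/W^2)$, so that
$$U_N=\int_0^\ell X(s)\,ds+O(Z^2/M),\qquad X(s)=\int\phi(\lambda)\,\mathbf P\Big(x-y(s)-\frac{\lambda\tau(s)}W\Big)\cdot\nu(s)\,d\lambda.$$
Here
$$X(s)=\frac1N\sum_kw\Big(\frac{k\cdot\nu}N,\frac{k\cdot\tau}W\Big)e\big(t|k|^2+k\cdot(x-y(s))\big),$$
with $w$ in a bounded set of Schwartz functions. Let $\Lambda=\{(h,2th-l):h,l\in\Z^2\}$, and define a norm on $\R^4$ by
$$|(h,z)|_s=\max\big(|h\cdot\nu|/N,\ |h\cdot\tau|/W,\ N|z\cdot\nu|,\ W|z\cdot\tau|\big).$$
Let $n(s)$ be the number of points of $\Lambda$ of norm at most $1$. By a covering argument there are $O(R^4n(s))$ points of norm at most $R$, for any $R\ge1$. So squaring and applying Poisson summation gives
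$$|X(s)|^2\ll\frac1M\sum_{(h,z)\in\Lambda}(1+|(h,z)|_s)^{-5}\ll\frac{n(s)}M.$$

A non-zero point of $\Lambda$ with $|z|\le Z/N$ has $h\ne0$, and in fact $|h|>N/(2Z^2)$. Otherwise twice a non-zero coordinate of $h$ would give an excluded value of $q$. Hence the set
$$\mathscr P=\{(h,z)\in\Lambda:\ |h|\le4N,\ |z|\le Z/(2N)\}$$
has $O(Z^4)$ elements. Call $s$ \emph{bad} if $|h\cdot\tau(s)|\le2W$ for some non-zero point of $\mathscr P$. By \eqref{vdc} the bad $s$ have measure $\ll Z^4(Z^2/M)^{1/\mu}=Z^{-2}$.

Divide the range $|z\cdot\tau|\le M/N$ into $O(M/Z)$ intervals of length $Z/(4N)$. If two points counted by $n(s)$ have $z\cdot\tau$ in the same interval, then their difference lies in $\mathscr P$ and has $|h\cdot\tau|\le2W$. So $n(s)\ll Z^3M$ for all $s$, and $n(s)\ll M/Z$ unless $s$ is bad. Therefore $\int|X|\,ds\ll Z^{-2}Z^{3/2}+Z^{-1/2}$, as required.
\end{proof}

We can now sum over $N$, assuming as we may that $t\in[0,1]$. Call $N$ \emph{deep} for the reduced fraction $a/q$ if $r\le\frac12q^{-1-\sigma}$. In that case $|t-a/q|\le r^2/4\le1/(16q^2)$, and at most one such fraction has its denominator in any range $[Q,2Q)$. By \eqref{deep}, the $N$ which are deep for some fraction with $q\ge Q$ contribute $O(Q^{-\sigma})$ to $\sum|U_N|$.

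Suppose that $N$ is not deep for any fraction and that $|U_N|\ge\delta$. The fraction given by Proposition~\ref{curve}, in lowest terms, has $r\ge\delta^C$. So either $N\le\delta^{-C}$ or $\delta^C\le N|qt-a|\le\delta^{-C}$. By Lemma~\ref{cluster} there are $O(\log(1/\delta))$ such $N$. Thus the estimates \eqref{abs} hold for the $U_N$ which are not deep. Hence $\sum_N|U_N|\ll1$, and $u_\gamma$ is bounded.

Finally let $t_0$ be irrational, and let $Q\ge1/\delta$ exceed the bound $\delta^{-C}$ in Proposition~\ref{curve}. Choose $\kappa>0$ so that $\|qt\|\ge\kappa$ whenever $q\le Q$ and $|t-t_0|\le\kappa$. For these $t$, and for $N>Q/\kappa$, we have $|U_N|<\delta$. Such an $N$ can be deep only for denominators $q>Q$, since deepness implies $\|qt\|\le1/N$. Therefore
$$\sum_{N>Q/\kappa}|U_N(t,x)|\ll\delta^{1/2}+\delta^\sigma\qquad(|t-t_0|\le\kappa).$$
The remaining finite sum is continuous in $(t,x)$. This completes the proof of Theorem~\ref{main}.

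\section{The ringing effect and proof of Theorem \ref{ring}}

By section 5, it is enough to prove items 1 and 2 for the corner series $u$ arising from a function \eqref{corner}. Take $M$ from Lemma~\ref{locate}, and for admissible $P$ let
$$\mathscr F_P=\{L:\ L_j\le M\text{ for all }j\notin P\}.$$
By that lemma and \eqref{abs}, $u(t_0,\cdot)$ differs by $O(\delta^{1/2})$ from the sum of the $S_L$ over $\bigcup_P\mathscr F_P$. Subsets of admissible sets are admissible, and $\mathscr F_P\cap\mathscr F_{P'}=\mathscr F_{P\cap P'}$. By inclusion and exclusion, this sum is a finite linear combination of the functions $u_P=\sum_{L\in\mathscr F_P}S_L(t_0,\cdot)$.

Let $A\nu_i=t_0\nu_i$ for $i\in P$, and put $B=t_0I-A$. The Fourier coefficients of $u_P$ are
$$e(k\cdot Ak)\times e(k\cdot Bk)\prod_{j\notin P}\varphi(\xi_j/M)\times m(\xi).$$
The middle factor is a smooth compactly supported function of the $\xi_j$ with $j\notin P$ alone. It acts on $F$ by convolution with a Schwartz function in the corresponding variables $y_j$. So by \eqref{gauss}, $u_P$ is a finite combination of translates of the periodisation of
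\begin{equation}\label{piece}
\Phi(x)\prod_{i\in P,\ i\le r}\sgn(\nu_i\cdot x),
\end{equation}
where $\Phi$ is a Schwartz function. Each $\nu_i$ which appears lies in $\mathscr N$ and has $t_0\in K_{\nu_i}$. Item 1 is clear for translates of \eqref{piece}, and it is preserved under uniform limits. It therefore holds for their periodisations, and on letting $\delta\to0$ it holds for $u(t_0,\cdot)$.

For item 2 put $W_\ep(y)=u(t_0\pm\ep^2,x_0+\ep y)$. This is the value at time $\pm1$ of the solution on $\R^d$ with data $u(t_0,x_0+\ep y)$. These data are uniformly bounded and converge to $g$. So $W_\ep$ converges to the stated limit as a tempered distribution.

By Lemma~\ref{locate}, when $\ep$ is small every term with $|S_L(t_0\pm\ep^2,x)|\ge\delta$ has all $L_i\le\delta^{-C}/\ep$. By \eqref{abs}, $W_\ep$ is then within $O(\delta^{1/2})$ of a bounded function whose frequencies are $O(\delta^{-C})$. This function has gradient $O(\delta^{-C})$, by Bernstein's inequality. Since $\delta$ is arbitrary, the Arzel\`a--Ascoli theorem and a diagonal argument show that every sequence $\ep\to0$ has a subsequence along which $W_\ep$ converges in $L^\infty_{\rm loc}$. The limit has already been identified, so item 2 follows. The formula for \eqref{step} holds because the solution with data $\sgn s$ is odd and, at time $\pm1$, has derivative
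$$2\int e(\pm\eta^2+s\eta)\,d\eta=\sqrt2\,e^{\pm i\pi/4}e(\mp s^2/4).$$

For item 3, let $\delta$ tend to zero along a sequence. The approximations above involve only countably many hyperplanes, and off their union they converge uniformly to a version of $U(t_0,\cdot)$. Almost every point of a given hyperplane with normal $\nu$ lies on none of the others. At such a point $U(t_0,\cdot)$ has a limit from each side, and $g$ has the form \eqref{step}. Suppose that the jump vanished almost everywhere on each of the hyperplanes $p+b/q+\nu^\perp$ of section 3. By dominated convergence the right side of \eqref{dual}, with $\Theta=\Theta_\ep$ as in \eqref{plate}, would tend to zero. But the left side is a non-zero constant. This proves item 3.

\section{Proof of Corollary \ref{pot}}

We use the expansion in translations familiar from the theory of Fresnel integrals (see Albeverio \& H\o egh-Krohn 1976). Fix $t$, and put $Y(s)=T_{(t-s)I}U_V(s,\cdot)$. Then $Y(0)=U(t,\cdot)$, $Y(t)=U_V(t,\cdot)$, and $2\pi iY'=\widetilde V(s)Y$, where
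$$\widetilde V(s)g(x)=\sum_l\hat V(s,l)\,e\big((t-s)|l|^2+l\cdot x\big)\,g\big(x+2(t-s)l\big).$$
This operator has norm at most $\sum_l|\hat V(s,l)|$ on each of $L^2(\T^d)$, $L^\infty(\T^d)$ and $C(\T^d)$. The Picard series, started from either end of the interval between $0$ and $t$, therefore preserves boundedness and continuity. So $\|U_V(t,\cdot)\|_\infty\ll\|U(t,\cdot)\|_\infty$ on bounded time intervals, with a constant depending on $V$ and the interval. Also $U_V(t,\cdot)$ is continuous if and only if $U(t,\cdot)$ is. The corollary now follows from Theorem~\ref{main}.

\section*{References}
{\small\parindent=0pt\parskip=3pt

Albeverio, S. \& H\o egh-Krohn, R. 1976, {\it Mathematical theory of Feynman path integrals}, Lecture Notes in Math. 523, Springer.

Arkhipov, G. I. \& Oskolkov, K. I. 1989, On a special trigonometric series and its applications, {\it Math. USSR Sbornik} {\bf 62}, 145--155.

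Berry, M. V. \& Klein, S. 1996, Integer, fractional and fractal Talbot effects, {\it J. Modern Optics} {\bf 43}, 2139--2164.

Biondini, G. \& Trogdon, T. 2017, Gibbs phenomenon for dispersive PDEs on the line, {\it SIAM J. Appl. Math.} {\bf 77}, 813--837.

Cassels, J. W. S. 1959, {\it An introduction to the geometry of numbers}, Springer.

DiFranco, J. C. \& McLaughlin, K. T.-R. 2005, A nonlinear Gibbs-type phenomenon for the defocusing nonlinear Schr\"odinger equation, {\it Int. Math. Res. Pap.} {\bf 8}, 403--459.

Erdo\u gan, M. B., Huynh, C. N. Y. \& McConnell, R. 2023, Talbot effect on the sphere and torus for $d\ge2$, arXiv:2304.12363.

Erdo\u gan, M. B. \& Tzirakis, N. 2013, Talbot effect for the cubic non-linear Schr\"odinger equation on the torus, {\it Math. Res. Lett.} {\bf 20}, 1081--1090.

Fefferman, C. 1971, On the divergence of multiple Fourier series, {\it Bull. Amer. Math. Soc.} {\bf 77}, 191--195.

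Garaev, M. Z. 2002, On a multiple trigonometric series, {\it Acta Arith.} {\bf 102}, 183--187.

Green, B. \& Tao, T. 2012, The quantitative behaviour of polynomial orbits on nilmanifolds, {\it Ann. of Math.} {\bf 175}, 465--540.

Kapitanski, L. \& Rodnianski, I. 1999, Does a quantum particle know the time?, {\it IMA Vol. Math. Appl.} {\bf 109}, 355--371.

Krakowski, F. 1958, Eigenwerte und Minimalpolynome symmetrischer Matrizen in kommutativen K\"orpern, {\it Comment. Math. Helv.} {\bf 32}, 224--240.

McLaughlin, K. D. T.-R. \& Pitt, N. J. E. 2011, On ringing effects near jump discontinuities for periodic solutions to dispersive partial differential equations, arXiv:1107.1571.

Olver, P. J. 2010, Dispersive quantization, {\it Amer. Math. Monthly} {\bf 117}, 599--610.

Oskolkov, K. I. 1992, A class of I. M. Vinogradov's series and its applications in harmonic analysis, in {\it Progress in approximation theory}, Springer, 353--402.

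Rodnianski, I. 2000, Fractal solutions of the Schr\"odinger equation, {\it Contemp. Math.} {\bf 255}, 181--187.

Stein, E. M. 1993, {\it Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press.

Talbot, H. F. 1836, Facts relating to optical science. No. IV, {\it Phil. Mag.} {\bf 9}, 401--407.

Taylor, M. 2006, Short time behavior of solutions to nonlinear Schr\"odinger equations in one and two space dimensions, {\it Comm. Partial Differential Equations} {\bf 31}, 945--957.

Varchenko, A. N. \& Gelfand, I. M. 1987, Heaviside functions of a configuration of hyperplanes, {\it Funct. Anal. Appl.} {\bf 21}, 255--270.

}
\end{document}
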